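\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\rmax}{\widetilde{max}}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\rank}{rank}

\title{Symplectic forms on the boundary of the K\"ahler cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

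\begin{document}

\maketitle

\begin{abstract}
We decide when a nef class on a compact K\"ahler manifold that degenerates
only along curves contains a symplectic form deformation equivalent to a
K\"ahler form. This happens exactly when the Gromov--Witten invariants of the
non-zero homology classes annihilated by it all vanish. The dimension is
arbitrary, and the curves may be singular and reducible. On a threefold the
condition says that the canonical class is positive on each curve. We also
treat walls that contract a $\PP^1$-bundle. As an application, on a manifold
of dimension at least three with nef canonical class, the Gromov width is
strictly larger than any Seshadri constant that is computed by curves alone.
\end{abstract}

A natural problem in the symplectic topology of K\"ahler manifolds is to decide
which walls of the K\"ahler cone can be crossed by a deformation of the
symplectic form. A wall cannot be crossed if a homology class with a non-zero
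Gromov--Witten invariant has zero area on it. The question is whether anything
else stands in the way. In this paper we prove that nothing else does when the
wall degenerates only along curves.

For complex surfaces much is known. Biran~\cite{Bi} and Li and
Liu~\cite{LL} described symplectic cones when $b^+=1$, and Li and
Usher~\cite{LU} deformed symplectic forms by inflating along surfaces of
negative square. Bogomolov and de Oliveira~\cite{BO} proved that the minimal
resolution of a surface singularity has small deformations that are Stein.

In higher dimensions the results known to us concern walls on which the
canonical class is negative or zero. Ruan~\cite{Ru} detected Mori's extremal
rays on threefolds by Gromov--Witten invariants. Wilson~\cite{W1,W2} showed
that the walls of a Calabi--Yau threefold are detected in the same way, except
for those that disappear under a deformation of the complex structure. The
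invariants of flopping curves were computed by Bryan, Katz and
Leung~\cite{BKL}. When the canonical class is positive on a wall, there may be
neither an invariant that protects it nor a deformation of the complex
structure that removes it (see Example~\ref{rigid.ex}).

Our proof is a surgery. We cut out a neighborhood of the curves and put in its
place a deformation of that neighborhood. If the deformation is generic, then
either it is Stein, or it contains finitely many regular curves. In the first
case an exact symplectic form on it can be glued to the rest of the manifold
along a convex collar. In the second case the curves give a positive
Gromov--Witten invariant. No deformation of the whole complex manifold is
needed.

The results are stated in Section~\ref{state.sec}. We build the collar in
Section~\ref{collar.sec} and the deformed neighborhoods in
Section~\ref{model.sec}, and we glue them in Section~\ref{proof.sec}. The last
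section deals with walls that contract a $\PP^1$-bundle, where a different
argument is used. We do not settle the question for every wall. In particular,
we say nothing about contractions that have a fiber of dimension two or more.

Throughout, $(X,J)$ is a compact connected K\"ahler manifold of complex
dimension $n\ge2$, and $K$ is its canonical class. We write
$d^cu=-du\circ J$, and $d^c_{J'}$ for the same operator defined by another
almost complex structure $J'$. The symbol $\rmax$ denotes a regularized
maximum. It is smooth, convex and non-decreasing in both arguments, and it
equals the maximum when the arguments differ by at least $1/4$.

\section{Null loci and the symplectic cone}\label{state.sec}

\begin{defn}
The {\bf symplectic cone} $\cS(X)\subset H^2(X;\R)$ is the set of classes of
symplectic forms that can be joined to a K\"ahler form of $(X,J)$ by a path of
symplectic forms. The {\bf null locus} $\Null(\alpha)$ of a nef $(1,1)$-class
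$\alpha$ is the union of the irreducible subvarieties $W$ of positive dimension
with $\alpha^{\dim W}\cdot W=0$.
\end{defn}

The cone $\cS(X)$ is open. Thus if a class on the boundary of the K\"ahler cone
lies in $\cS(X)$, so do all nearby classes, including those beyond the wall.
The null locus is an analytic set, and it is empty exactly when $\alpha$ is
K\"ahler~\cite{DP,CT}.

\begin{thm}\label{main.thm}
Let $\alpha$ be a nef class whose null locus has dimension one. The following
are equivalent.
\begin{enumerate}
\item $\alpha\in\cS(X)$.
\item For every non-zero $\beta\in H_2(X;\Z)$ with $\alpha(\beta)=0$, all
Gromov--Witten invariants of $X$ in the class $\beta$ vanish.
\end{enumerate}
\end{thm}

We use two standard properties of Gromov--Witten invariants~\cite{FO,LT}. They
are unchanged by deformations of the symplectic form. Also, if the space of
stable maps for some tame almost complex structure consists of finitely many
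regular simple curves, then the invariant is their signed count. The first
property shows that (1) implies (2), since a non-constant holomorphic curve has
positive area.

Condition (2) can often be read off from the canonical class. Let
$C_1,\dots,C_k$ be the components of the null locus, and let $g_i$ be the
geometric genus of $C_i$.

\begin{cor}\label{num.cor}
Let $\alpha$ be as in Theorem~\ref{main.thm}, and let $n\ge3$.
\begin{enumerate}
\item If $K\cdot C_i>n-3$ for all $i$, then $\alpha\in\cS(X)$.
\item If $K\cdot C_i\le(n-3)(1-g_i)$ for some $i$, then $\alpha\notin\cS(X)$.
\end{enumerate}
In particular, on a threefold $\alpha\in\cS(X)$ if and only if $K\cdot C_i>0$
for all $i$.
\end{cor}

Let $\om$ be a K\"ahler form on $X$, let $b:\widetilde X\to X$ be the blowup at
a point $x$, and let $e$ be the class of the exceptional divisor. The Seshadri
constant $\eps(x)$ is the supremum of the numbers $c$ for which
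$b^*[\om]-ce$ is K\"ahler. By McDuff and Polterovich~\cite{MP}, the Gromov
width of $(X,\om)$ is at least $\eps(x)$; see also \cite[\S5.1]{La}.

\begin{cor}\label{width.cor}
Suppose that $n\ge3$, that $K$ is nef, and that the null locus of
$b^*[\om]-\eps(x)e$ has dimension one. Then the Gromov width of $(X,\om)$ is
strictly greater than $\eps(x)$.
\end{cor}

Our second theorem concerns a family of contracted curves. Let $X$ be
projective and let $f:X\to\PP^M$ be a morphism. Suppose that $E\subset X$ is a
connected complex submanifold, that $f$ is an embedding on $X\setminus E$, and
that $E=f^{-1}(Z)$ for a submanifold $Z\subset\PP^M$. Suppose also that
$\pi=f|_E:E\to Z$ is a $\PP^1$-bundle, and that the conormal bundle $N^*$ of
$E$ is ample on the fibers. Then
\[
\cV=\pi_*(K_{E/Z}\otimes N^*)
\]
is a vector bundle on $Z$. Let $\alpha$ be the pullback of the hyperplane
class.

\begin{thm}\label{ruled.thm}
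If $\cV$ has a nowhere vanishing smooth section, then $\alpha\in\cS(X)$. In
particular, $\alpha\in\cS(X)$ whenever $\rank\cV>\dim Z$. If
$\rank\cV=\dim Z$, then $\alpha\in\cS(X)$ if and only if the Euler number of
$\cV$ is zero.
\end{thm}

\section{A convex collar}\label{collar.sec}

In this section and the next two, $\alpha$ is a nef class with one-dimensional
null locus $C=C_1\cup\dots\cup C_k$. Thus $\alpha^n>0$ and
$\alpha\cdot C_i=0$ for all $i$. The curve $C$ has arbitrarily small open
neighborhoods that deformation retract onto it. On such a neighborhood
$\alpha$ is exact.

The following lemma is standard; compare~\cite[\S3]{DP}.

\begin{lem}\label{pos.lem}
A real $(1,1)$-class with positive degree on each $C_i$ has a smooth
representative that is positive near $C$.
\end{lem}

\begin{proof}
Let $\theta$ be a representative, let $\nu:\widetilde C\to C$ be the
normalization, and let $S$ be the singular set of $C$. Choose a function $v$ on
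$\widetilde C$ with $\nu^*\theta+dd^cv>0$. Let $l$ be a function on $X$ that is
smooth off $S$ and equals $\log|x|^2$ in local coordinates at each point of
$S$. For small $\delta>0$, the function $v+\delta l$ on $C\setminus S$
satisfies $\theta+dd^c(v+\delta l)>0$, and it tends to $-\infty$ at $S$.

Choose a smooth function $v'$ on a neighborhood of $S$ in $X$ with
$\theta+dd^cv'>0$. For large $A$, the function $\rmax(v+\delta l,v'-A)$ on $C$
equals $v'-A$ near $S$, and equals $v+\delta l$ outside a small neighborhood of
$S$. Extend it to a smooth function $u$ on $X$ that equals $v'-A$ near $S$.
Then $\theta+dd^cu$ is positive near $S$ and on the tangent lines of
$C\setminus S$.

Finally let $\rho$ be obtained by patching the functions $\sum|h_j|^2$ with a
partition of unity, where the $h_j$ are local generators of the ideal of $C$.
Along $C$ the form $dd^c\rho$ is semipositive, and at smooth points its kernel
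is $TC$. Hence $\theta+dd^c(u+A'\rho)$ is positive along $C$ for large $A'$.
\end{proof}

\begin{prop}\label{collar.prop}
There are a neighborhood $V$ of $C$, a function
$\phi:V\to[-\infty,\infty)$, and a closed $2$-form $\om_0$ on $X\setminus C$
with the following properties.
\begin{enumerate}
\item The function $\phi$ is smooth and strictly plurisubharmonic on
$V\setminus C$, and tends to $-\infty$ along $C$. Its sublevel sets
$\{\phi\le c\}$, $c\ll0$, form a basis of compact neighborhoods of $C$.
\item The form $\om_0$ tames $J$, and equals $dd^c\phi$ on $V\setminus C$.
\item Let $\lambda$ be a smooth $1$-form on $V$ that equals $d^c\phi$ outside a
compact subset of $V$. Then the form that is $d\lambda$ on $V$ and $\om_0$
elsewhere represents $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
By Collins and Tosatti~\cite[Theorem 1.1]{CT} and
Boucksom~\cite[Theorem 3.17]{Bo}, a nef class with $\alpha^n>0$ contains a
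K\"ahler current whose analytic singularities lie exactly along the null
locus. So for a suitable K\"ahler form $\kappa$ we have
\[
\theta+dd^c\varphi\ge2\kappa ,
\]
where $\theta$ is a smooth representative of $\alpha$, and $\varphi$ is smooth
off $C$ and tends to $-\infty$ along $C$. By Lemma~\ref{pos.lem}, applied to
$[\kappa]-\alpha$, we may choose $\theta$ so that $\theta\le\kappa$ near $C$.

Fix $c$ so negative that, near $\{\varphi\le c\}$, we have $\theta\le\kappa$
and $\theta=d\mu$ for a $1$-form $\mu$. On this set $dd^c\varphi\ge\kappa$.
Write $|v|^2=\kappa(v,Jv)$, and choose $m$ with
$\mu(v)^2+\mu(Jv)^2\le m^2|v|^2$ there.

Let $L$ be large. Take a function $\chi:\R\to[0,1]$ that is $1$ on
$(-\infty,c-L]$ and $0$ on $[c,\infty)$, with $|\chi'|\le2/L$. Define $h$ by
$h''=m^2\chi'^2$ and $h(t)=t$ for $t\ge c$. Then $1-4m^2/L\le h'\le1$. Put
\begin{align*}
\om_0&=\theta-d(\chi(\varphi)\mu)+dd^c(h(\varphi))\\
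&=(1-\chi)\theta+h'dd^c\varphi
 +h''d\varphi\wedge d^c\varphi-\chi'd\varphi\wedge\mu .
\end{align*}
We have $(1-\chi)\theta+dd^c\varphi\ge\kappa$. Hence, for large $L$, the sum of
the first two terms in the last line is at least $\kappa/2$. With
$s^2=d\varphi(v)^2+d\varphi(Jv)^2$ it follows that
\[
\om_0(v,Jv)\ge\tfrac12|v|^2+m^2\chi'^2s^2-m|\chi'|s|v|\ge\tfrac14|v|^2 .
\]
Take $V=\{\varphi<c-L\}$ and $\phi=h(\varphi)$. On this range $h$ is affine
with positive slope and $\chi=1$, which gives (1) and (2). The form in (3)
differs from $\theta$ by the differential of a smooth $1$-form on $X$.
\end{proof}

\section{Model neighborhoods}\label{model.sec}

We deform a neighborhood of $C$ by cutting and regluing along one circle in
each component. This is a version of the classical Schiffer variation.

Choose a smooth point of $C$ on each $C_i$. Around these points choose
coordinates $(z,w)\in\C\times\C^{n-1}$ and domains
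\[
P_i=\{|z|<3,\ |w|<1\}
\]
with disjoint closures, such that $C\cap\overline P_i=\{w=0\}$. Let
$N\subset V$ be a neighborhood that deformation retracts onto $C$ and satisfies
$N\cap\overline P_i\subset\{|w|<1/2\}$ for all $i$. After adding a constant to
$\phi$, we may assume that $\{\phi\le5\}$ is a compact subset of $N$. Put
$U=\{\phi<5\}$.

Let $R_i=P_i\cap\{|z|>1/2\}$. Let $\cB$ be the separable Banach space of
holomorphic maps $\xi:\bigsqcup R_i\to\C^{n-1}$ that extend continuously to the
closure. Fix a smooth function $\chi=\chi(|z|)$ that is $0$ near
$\{|z|\le1\}$ and $1$ near $\{|z|\ge2\}$. For small $\xi\in\cB$, the map
\[
\Psi_\xi(z,w)=(z,\widetilde w),\qquad \widetilde w=w+\chi\,\xi(z,w),
\]
is a local diffeomorphism on $N\cap R_i$. It is holomorphic outside
$\{1<|z|<2\}$. We can therefore define an integrable complex structure $J_\xi$
on $N$ that is the pullback of the standard structure by $\Psi_\xi$ on each
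$N\cap R_i$, and is $J$ elsewhere. The function $z$ is $J_\xi$-holomorphic on
$N\cap P_i$. The structure $J_\xi$ depends smoothly on $\xi$, and converges to
$J$ with all derivatives as $\xi\to0$.

Fix any K\"ahler form $\kappa$. From now on $\xi$ lies in a ball
$\cB_0\subset\cB$ about $0$, so small that $\kappa$ tames $J_\xi$ on
$\overline U$ and $\phi$ is strictly $J_\xi$-plurisubharmonic on
$\{0\le\phi\le5\}$.

\begin{lem}\label{curves.lem}
The manifold $(U,J_\xi)$ contains only finitely many irreducible compact
curves, and it is Stein if there are none. Each such curve $\Gamma$ lies in
$\{\phi<0\}$, and
\[
[\Gamma]=\sum m_i[C_i]\quad\text{in }H_2(N;\Z),
\]
where $m_i\ge0$ is the degree of $z$ on $\Gamma\cap P_i$. The $m_i$ are not all
zero.
\end{lem}

\begin{proof}
The manifold $(U,J_\xi)$ is strongly pseudoconvex. By Grauert~\cite{Gr}, the
union of its compact irreducible analytic subsets of positive dimension is a
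compact analytic set, and the manifold is Stein if this set is empty. A compact
irreducible analytic subset of dimension $d$ has positive $\kappa^d$-volume, so
its class in $H_{2d}(N)=H_{2d}(C)$ is non-zero. Hence $d\le1$, and the first
assertion follows. The maximum principle shows that $\Gamma\subset\{\phi<0\}$.

Since $\Gamma\cap\overline P_i\subset\{|w|<1/2\}$, the map $z$ from
$\Gamma\cap P_i$ to the disc is proper. Its fibers are finite, because each
slice $\{z=\mathrm{const}\}$ is mapped by $w$ or $\widetilde w$ locally
biholomorphically to $\C^{n-1}$. Its degree $m_i$ is the intersection number of
$\Gamma$ with the hypersurface $N\cap P_i\cap\{z=0\}$, which is closed in $N$.
These hypersurfaces are dual to the basis $[C_i]$ of $H_2(N;\Z)$. Finally
$[\Gamma]\ne0$, since $\Gamma$ has positive area.
\end{proof}

Let $\nu:\Sigma\to(U,J_\xi)$ be the normalization of an irreducible compact
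curve, and let $g$ be the genus of $\Sigma$. We call the curve {\bf regular} if
the map $H^1(\Sigma,T\Sigma)\to H^1(\Sigma,\nu^*TU)$ is onto. This is the usual
transversality condition when the complex structure of the domain varies. Near
a regular curve, the space of unparametrized simple curves of genus $g$ is a
manifold of complex dimension
\begin{equation}\label{index.eq}
(n-3)(1-g)-K\cdot\nu_*[\Sigma].
\end{equation}
We call $\xi$ {\bf generic} if every irreducible compact curve in $(U,J_\xi)$
is regular.

\begin{prop}\label{generic.prop}
The generic $\xi$ contain a residual subset of $\cB_0$. For generic $\xi$, the
number (\ref{index.eq}) is zero for every irreducible compact curve in
$(U,J_\xi)$.
\end{prop}

\begin{proof}
The second assertion follows from the finiteness in Lemma~\ref{curves.lem}.

For the first we apply the Sard--Smale theorem to the universal space of simple
curves, as in~\cite[Chapter 3]{MS}, with the domain ranging over Teichm\"uller
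space. What has to be checked is that variations of $\xi$ span the cokernel at
each simple curve $\nu:\Sigma\to(U,J_\xi)$. By Serre duality, the dual of this
cokernel consists of the sections
\[
\vartheta\in H^0(\Sigma,K_\Sigma\otimes\nu^*\Omega^1_U)
\quad\text{with}\quad
\vartheta(d\nu)=0\ \text{ in }H^0(\Sigma,K_\Sigma^2).
\]
Suppose that such a $\vartheta$ annihilates all variations of $\xi$. We show
that $\vartheta=0$.

Choose $i$ with $m_i>0$. Over $R_i$ write
$\vartheta=\vartheta_0\otimes dz+\sum_j\vartheta_j\otimes d\widetilde w_j$,
where the coefficients are holomorphic $1$-forms on $\nu^{-1}(R_i)$. The
Cauchy--Riemann equation there says that $z\circ\nu$ and
$\widetilde w\circ\nu$ are holomorphic. A variation $\dot\xi$ that vanishes on
the other domains $R_{i'}$ therefore contributes the term
$\dbar\big((\chi\dot\xi)\circ\nu\big)$ to the $\widetilde w$-component of the
linearized equation. This term is supported over $\{1<|z|<2\}$. Pairing it with
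$\vartheta$ and using Stokes' theorem, we obtain
\begin{equation}\label{period.eq}
\sum_j\int_{\nu^{-1}(P_i\cap\{|z|=r\})}(\dot\xi_j\circ\nu)\,\vartheta_j=0
\end{equation}
for almost every $r\in(2,3)$.

Let $\Sigma'=\nu^{-1}(P_i\cap\{2<|z|<3\})$. The map $z\circ\nu$ presents
$\Sigma'$ as a branched cover of degree $m_i$ of an annulus, and $w\circ\nu$ is
holomorphic on $\Sigma'$. In (\ref{period.eq}) take $\dot\xi$ to have the single
non-zero component $\dot\xi_j=z^lp(w)$, with $l\in\Z$ and $p$ a polynomial. We
find that all Laurent coefficients of the trace of $p(w\circ\nu)\vartheta_j$
vanish. Hence this trace is zero on the annulus.

Because $\nu$ is simple, the $m_i$ points over a general $z$ have distinct
values of $w$, and these are separated by polynomials. So $\vartheta_j=0$ on
$\Sigma'$ for every $j\ge1$. The equation $\vartheta(d\nu)=0$ now reads
$\vartheta_0\,d(z\circ\nu)=0$, which gives $\vartheta_0=0$ on $\Sigma'$. As
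$\Sigma$ is connected, $\vartheta=0$.
\end{proof}

\section{Proof of Theorem~\ref{main.thm}}\label{proof.sec}

The theorem is a consequence of the following dichotomy.

\begin{prop}\label{dich.prop}
Let $\xi$ be generic and sufficiently small.
\begin{enumerate}
\item Suppose that $(U,J_\xi)$ has no compact curves. Then there is an almost
complex structure $J'$ on $X$, equal to $J$ outside the $P_i$, that is tamed
both by $\kappa$ and by a symplectic form in the class $\alpha$.
\item Otherwise $X$ has a positive Gromov--Witten invariant in a non-zero class
$\beta$ with $\alpha(\beta)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho:X\to[0,1]$ be smooth, equal to $1$ on $\{\phi\le3\}$ and supported in
$\{\phi<4\}$. At a point $p\in U$ put $J'=J_{\rho(p)\xi}$, and put $J'=J$
outside $U$. Then $\kappa$ tames $J'$. Define a closed form on $X\setminus C$
by
\[
\om_1=dd^c_{J'}\phi\ \text{ on }U\setminus C,\qquad
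\om_1=\om_0\ \text{ elsewhere}.
\]
As $\xi\to0$, we have $J'\to J$ and $\om_1\to\om_0$ uniformly on the compact
set $X\setminus\{\phi<0\}$. So $\om_1$ tames $J'$ on that set when $\xi$ is
small.

(1) By Lemma~\ref{curves.lem}, $(U,J_\xi)$ is Stein. Let $u$ be a smooth
strictly plurisubharmonic function on it. Choose $\delta>0$ with
$\delta|u|<1/4$ on $\{\phi\le3\}$, and put
\[
\psi=\rmax(\phi,1+\delta u)\quad\text{on }\{\phi<3\}.
\]
This function equals $1+\delta u$ where $\phi\le0$, and equals $\phi$ where
$\phi\ge2$. It is smooth and strictly $J_\xi$-plurisubharmonic. The form that
is $dd^c_{J'}\psi$ on $\{\phi<3\}$ and $\om_1$ elsewhere is therefore smooth
and closed, and it tames $J'$. It represents $\alpha$ by
Proposition~\ref{collar.prop}(3).

(2) Repeat the construction with $\psi=\rmax(\phi,1)$. This gives a closed form
$\om_2$ in the class $\alpha$ with $\om_2(v,J'v)\ge0$ for all $v$. The
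inequality is strict for $v\ne0$ outside $\{\phi<2\}$. Thus a $J'$-holomorphic
stable map whose class is annihilated by $\alpha$ has all its non-constant
components in $\{\phi\le2\}$, where $J'=J_\xi$. Their images are among the
finitely many curves of Lemma~\ref{curves.lem}.

Among these curves consider those of least $\kappa$-area, and among those
choose one of least geometric genus $g$. Let $\beta$ be its class in $X$. Then
$\beta\neq0$, and $\alpha(\beta)=0$ because $\alpha$ is exact on $N$.

Consider a stable map of arithmetic genus $g$ in the class $\beta$, with no
marked points. By the minimality of the area, it has exactly one non-constant
component, and this component is simple. By the minimality of $g$, the
normalization of this component has genus at least $g$. So the dual graph is a
tree, and all other components are rational. Stability then excludes other
components altogether.

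The space of such stable maps thus consists of the normalizations of the curves
of genus $g$ and class $\beta$ in $(U,J_\xi)$. It is finite and non-empty. By
Proposition~\ref{generic.prop} its points are regular and of index zero. Each
counts with the sign $+1$, because $J'$ is integrable near its image. The
invariant of genus $g$ in the class $\beta$ is therefore positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
We have already seen that (1) implies (2). If (2) holds, then a small generic
$\xi$ falls under the first case of Proposition~\ref{dich.prop}. The segment
from $\kappa$ to the form found there consists of forms that tame $J'$, and so
of symplectic forms. Hence $\alpha\in\cS(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{num.cor}]
(1) By Lemma~\ref{curves.lem}, a compact curve $\Gamma$ in $(U,J_\xi)$ has
$K\cdot\Gamma>n-3$. The number (\ref{index.eq}) is then negative, whatever the
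genus. So for generic $\xi$ there are no compact curves, and
Proposition~\ref{dich.prop}(1) applies.

(2) By Baire's theorem there is a small $\xi$ such that $\xi/l$ is generic for
every integer $l\ge1$. The map $\Psi_{t\xi}$ is holomorphic in $t$, so the
manifolds $(U,J_{t\xi})$, $|t|<1$, form a holomorphic family. Let $\nu$ be the
normalization of $C_i$. Its deformations in this family form an analytic germ.
The dimension of this germ is at least one more than the number
(\ref{index.eq}), and hence is positive.

The only compact curves for $t=0$ are the components of $C$, so $\nu$ is an
isolated point of the fiber over $t=0$. The function $t$ is thus non-constant
on a curve through $\nu$ in the germ, and it takes all small values. Therefore
$(U,J_{\xi/l})$ contains a compact curve for large $l$.
Proposition~\ref{dich.prop}(2) shows that $\alpha\notin\cS(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{width.cor}]
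Let $D\subset\widetilde X$ be the exceptional divisor, and put
$\alpha=b^*[\om]-\eps(x)e$. No component $C_i$ of the null locus lies in $D$,
and each one meets $D$. Since $K$ is nef,
\[
K_{\widetilde X}\cdot C_i\ge(n-1)\,D\cdot C_i>n-3 .
\]
Choose the domains $P_i$ disjoint from $D$. Take for $\kappa$ a K\"ahler form
in a class $b^*[\om]-c_0e$, with $c_0$ small, that is a standard symplectic
blowup of a K\"ahler form cohomologous to $\om$.

As in the preceding proof, we obtain an almost complex structure $J'$ that is
standard near $D$ and is tamed by $\kappa$ and by a form in the class $\alpha$.
Taming is an open condition, so $J'$ is also tamed by a closed form in a class
$b^*[\om]-c_1e$ with $c_1>\eps(x)$. Join this form to $\kappa$ by a segment
$\widetilde\om_s$, and write $[\widetilde\om_s]=b^*[\om]-c_se$.

Each $\widetilde\om_s$ tames the standard complex structure on $D$. By Moser's
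theorem and the symplectic neighborhood theorem, an isotopy makes the whole
family standard near $D$. We can now blow down as in~\cite[\S2.1]{MP}. The
result is a path of cohomologous symplectic forms on $X$, the first of which is
isotopic to $\om$ and the last of which contains a ball of capacity $c_1$. By
Moser's theorem, $(X,\om)$ contains such a ball.
\end{proof}

\section{Proof of Theorem~\ref{ruled.thm}}

A neighborhood of $E$ need not be strongly pseudoconvex, so here we perturb the
form directly. Real parts of holomorphic $2$-forms were used by Lee and
Parker~\cite{LP} to remove holomorphic curves from K\"ahler surfaces. We use
$2$-forms that are holomorphic only along the fibers.

Fix a K\"ahler form $\kappa$, and measure lengths with its metric. Let $\om_0$
be the pullback by $f$ of the Fubini--Study form, and write
$\|v\|^2=\om_0(v,Jv)$. Call $v$ {\bf null} if $\|v\|=0$. Non-zero null vectors
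occur only at points of $E$, and the null vectors tangent to $E$ are those
tangent to the fibers of $\pi$.

\begin{lem}\label{pert.lem}
Suppose that $\sigma$ and $\tau$ are exact real $2$-forms on $X$ such that:
\begin{enumerate}
\item $|\sigma(v,Jv)|\le\|v\|\,\ell(v)$ for all unit vectors $v$, where $\ell$
is continuous and vanishes on null vectors;
\item $|\iota_v\sigma|^2+\tau(v,Jv)>0$ for all unit null vectors $v$.
\end{enumerate}
Then $[\om_0]\in\cS(X)$.
\end{lem}

\begin{proof}
Let $Bv$ be the vector dual to $\iota_v\sigma$, so that
$\sigma(v,Bv)=|\iota_v\sigma|^2$. By the Cauchy--Schwarz inequality for the
semipositive form $\om_0$, there is a constant $c>0$ with
$|\om_0(v,Bv)|\le c\|v\|\,|\iota_v\sigma|$. Put $a=1/(4c^2)$ and
\[
\om_\delta=\om_0+\delta\sigma+a\delta^2\tau,\qquad A_\delta=J+2a\delta B .
\]
For a unit vector $v$,
\begin{align*}
\om_\delta(v,A_\delta v)={}&\|v\|^2+\delta\sigma(v,Jv)+2a\delta\,\om_0(v,Bv)\\
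&+2a\delta^2|\iota_v\sigma|^2+a\delta^2\tau(v,Jv)+O(\delta^3).
\end{align*}
The second term is at least $-\frac14\|v\|^2-\delta^2\ell(v)^2$. The third is at
least $-\frac14\|v\|^2-a\delta^2|\iota_v\sigma|^2$. Hence
\[
\om_\delta(v,A_\delta v)\ge\tfrac12\|v\|^2+
\delta^2\Big(a|\iota_v\sigma|^2+a\tau(v,Jv)-\ell(v)^2-O(\delta)\Big).
\]
For small $\delta$ the bracket is positive on a fixed neighborhood of the null
vectors in the unit sphere bundle. Outside that neighborhood $\|v\|$ is bounded
below. So $\om_\delta(v,A_\delta v)>0$ for all $v\ne0$ when $\delta$ is small.
We also have $\kappa(v,A_\delta v)>0$. Every form on the segment from $\kappa$
to $\om_\delta$ is therefore non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ruled.thm}]
Let $I$ be the ideal sheaf of $E$. We first show that the map
\begin{equation}\label{lift.eq}
f_*(I\,\Omega^1_X)\longrightarrow\pi_*(N^*\otimes K_{E/Z})=\cV
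\end{equation}
is onto. On a fiber of $\pi$, the bundle $\Omega^1_X$ has a filtration with
quotients $N^*$, a trivial bundle, and $\cO(-2)$. Since $N^*$ is ample on the
fibers,
\[
R^1\pi_*(\mathrm{Sym}^lN^*\otimes\Omega^1_X|_E)=0\qquad(l\ge2).
\]
By the theorem on formal functions, $R^1f_*(I^2\Omega^1_X)=0$. The kernel of
$N^*\otimes\Omega^1_X|_E\to N^*\otimes K_{E/Z}$ has a filtration with quotients
$N^*\otimes N^*$ and $N^*\otimes\pi^*\Omega^1_Z$, so its first direct image
vanishes as well. This proves that (\ref{lift.eq}) is onto.

Now let $\vartheta$ be a nowhere vanishing smooth section of $\cV$. Write it as
a finite sum $\sum\chi_j\vartheta_j$. Here $\chi_j$ is a smooth complex
function with compact support in an affine open set $U_j\subset\PP^M$, and
$\vartheta_j$ is a holomorphic section of $\cV$ over $Z\cap U_j$. Lift
$\vartheta_j$ through (\ref{lift.eq}) to a holomorphic $1$-form $\gamma_j$ on
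$f^{-1}(U_j)$ that vanishes at the points of $E$. Put
\[
\sigma=\operatorname{Re}\,d\Big(\sum(\chi_j\circ f)\,\gamma_j\Big).
\]

The forms $d\gamma_j$ are of type $(2,0)$, so they vanish on $(v,Jv)$. The
derivatives of $\chi_j\circ f$ along $v$ and $Jv$ are bounded by a constant
times $\|v\|$. Thus condition (1) of Lemma~\ref{pert.lem} holds with $\ell(v)$
a large multiple of $\sum_j\eta_j|\gamma_j(v)|$, where $\eta_j$ is a cutoff
function equal to $1$ on the support of $\chi_j\circ f$.

For $v$ tangent to a fiber, the covector $\iota_v\sigma$ is, up to sign, the
real part of $\vartheta(v)\in N^*$. So $|\iota_v\sigma|^2=q(v,Jv)$ for a
non-negative $2$-form $q$ along the fibers. Its integral over every fiber is
positive, since $\vartheta$ vanishes identically on none of them. Choose
positive area forms $\bar q$ on the fibers with the same integrals. Solve
$d\mu=\bar q-q$ on the fibers, with $\mu$ depending smoothly on the point of
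$Z$, and extend $\mu$ to a $1$-form on $X$. Then
\[
|\iota_v\sigma|^2+d\mu(v,Jv)>0
\]
for all non-zero null vectors tangent to $E$.

Let $\rho\ge0$ be a smooth function that equals the squared distance to $E$
near $E$. At points of $E$ we have $dd^c\rho(v,Jv)\ge0$, with equality only for
$v\in TE$. By compactness, condition (2) of Lemma~\ref{pert.lem} holds for
$\tau=d\mu+A\,dd^c\rho$ with $A$ large. Hence $\alpha\in\cS(X)$.

A complex vector bundle on $Z$ has a nowhere vanishing smooth section if its
rank exceeds $\dim Z$, and also if its rank equals $\dim Z$ and its Euler
number is zero. It remains to treat the case in which $\rank\cV=\dim Z$ and the
Euler number is not zero.

Let $F$ be a fiber. Every curve annihilated by $\alpha$ is a fiber, so the
stable maps of genus zero in the class $[F]$ are the fibers themselves. Since
$H^0(F,N)=0$, their moduli space is the smooth manifold $Z$. Its obstruction
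bundle is $R^1\pi_*N=\cV^*$. The Gromov--Witten invariant of $[F]$ is the Euler
number of this bundle~\cite[\S7.2]{MS}, which is not zero. So
$\alpha\notin\cS(X)$.
\end{proof}

\begin{rmk}
On a threefold, Theorem~\ref{ruled.thm} decides every wall that contracts a
smooth ruled surface $E$ along its ruling to a smooth curve $Z$. If $N$ has
degree $-m$ on a fiber $F$, then $K\cdot F=m-2$ and $\cV$ has rank $m-1$.

For $m\ge3$ the class $\alpha$ lies in $\cS(X)$. For $m=2$ we have
$K|_E=\pi^*L$ for a line bundle $L$ on $Z$, and $\cV=L\otimes K_Z^{-1}$ by
adjunction. So $\alpha\in\cS(X)$ exactly when $\deg L=2g(Z)-2$. For a
Calabi--Yau threefold this singles out the elliptic ruled surfaces, in
agreement with Wilson~\cite{W1,W2}. For $m=1$ the fibers are regular, and their
one-point invariant with the insertion $[\kappa]^2$ is $\int_E\kappa^2>0$. So
$\alpha\notin\cS(X)$, as in~\cite{Ru}.
\end{rmk}

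\begin{example}\label{rigid.ex}
Let $X=\PP(\cO\oplus\cO(3,3))$ over $\PP^1\times\PP^1$, and let $E$ be the
section with normal bundle $\cO(-3,-3)$. Each ruling of $E$ spans an extremal
ray of this toric threefold, and its contraction has $m=3$. The corresponding
wall can therefore be crossed symplectically. On the other hand, the bundles
$\cO(\pm(3,3))$, $\cO$ and $T(\PP^1\times\PP^1)$ have no first cohomology, so
$H^1(X,TX)=0$. Thus the wall persists under every small deformation of the
complex structure.
\end{example}

\begin{question}
Let a projective threefold have a birational contraction whose fibers have
dimension at most one, and suppose that the canonical class is positive on
every contracted curve. Does the pullback of an ample class always lie in the
symplectic cone? We have shown that it does for small contractions and for
contractions of smooth ruled surfaces. The open cases are those of a divisor
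that is singular, or that has singular or irrational fibers.
\end{question}

\end{document}
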